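\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{mathptmx,amsmath,amssymb,mathtools}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ass}{Ass}
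\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\title[Equations for sets without isolated points]{Equations for algebraic and analytic sets without isolated points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a closed subset of affine $n$-space, $n\geq2$, over an algebraically closed field of characteristic zero is the zero set of $n-1$ polynomials if and only if it has no isolated point. Its dimension and singularities are arbitrary. For subsets of codimension at least two in any smooth affine variety, we show that the only further obstruction lies in the Chow group of one-cycles, and that it vanishes when all components have dimension at least two. We use blow-ups and smoothings of nodal curves to construct defining ideals of analytic spread less than $n$. We also characterize the germs that are pole sets of maximal plurisubharmonic functions with analytic singularities.
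\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
The arithmetic rank of a closed subset $V$ of an affine variety $X$ is the least number of regular functions whose common zero set is $V$. If $\dim X=n$ and $V$ has an isolated point, this number is at least $n$, by Krull's principal ideal theorem. For $X=\bA^n$, Storch \cite{St} and Eisenbud--Evans \cite{EE} lowered Kronecker's upper bound $n+1$ to $n$. The remaining question about this bound is whether $n-1$ equations suffice for every set without isolated points.

Lyubeznik \cite{Ly88,Ly92} proved that they do in positive characteristic, and in every characteristic when $V$ is locally a complete intersection. His theorem extends results on curves due to Cowsik--Nori \cite{CN} in the first case, and to Ferrand, Szpiro, Boraty\'nski and Mohan Kumar \cite{Fe,Sz,Bo,MK} in the second. It leaves open the case of arbitrary singularities in characteristic zero. There, positive results have been published for special classes, such as the space curves of \cite{Br,Moh,GS}.

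The question also has a local form. If $I$ is an ideal of positive dimension in an $n$-dimensional regular local ring $R$, then $H^n_I(R)=0$ by the Hartshorne--Lichtenbaum theorem \cite{Ha}. One asks whether this vanishing is always explained by $n-1$ equations.

Our starting point is a recent result of Do and Pham \cite{DP} in pluripotential theory. Using McAdam's theorem \cite{McA}, they show that if $u=c\log|J|+O(1)$ is a maximal plurisubharmonic function near a point of $\bC^n$, then the analytic spread $\ell(J)$ is less than $n$. Equivalently, no divisor of the normalized blow-up of $J$ is contracted to that point. They deduce that the pole set of $u$ has no isolated point. An ideal with $\ell(J)<n$ has a reduction generated by $n-1$ elements \cite{NR}. The local question above is therefore the converse problem: does every germ of positive dimension carry an ideal with this property?

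In this paper we answer the global and the local question affirmatively. Throughout, $k$ is an algebraically closed field of characteristic zero.

\begin{theorem}\label{thm:main}
Let $n\geq2$. A closed subset of $\bA^n_k$ is the zero set of $n-1$ polynomials if and only if it has no isolated point.
\end{theorem}

On other affine varieties there is an obstruction in the Chow group $\CH_1(X)$ of one-cycles. We show that it is the only new one.

\begin{theorem}\label{thm:smooth}
Let $X$ be a smooth affine variety of dimension $n\geq3$ over $k$, and let $V\subset X$ be closed of codimension at least two. Then $V$ is the zero set of $n-1$ regular functions if and only if it has no isolated point and satisfies the following condition:
\begin{itemize}
\item[$(*)$] there is a one-cycle $z$ supported on $V$, with class zero in $\CH_1(X)$, in which every one-dimensional irreducible component of $V$ has positive coefficient.
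\end{itemize}
In particular, $n-1$ functions suffice if all components of $V$ have dimension at least two.
\end{theorem}

The main work is to find equations in a neighborhood of $V$.

\begin{proposition}\label{prop:near}
Let $n\geq3$, and let $X$ be a smooth affine variety of dimension $n$ over $k$, or the spectrum of $k[[x_1,\ldots,x_n]]$ or $\bC\{x_1,\ldots,x_n\}$. Let $V\subset X$ be a nonempty closed set of codimension at least two, with no component of dimension zero. If $X$ is a variety, assume $(*)$. Then there are $n-1$ functions whose zero set coincides with $V$ in a neighborhood of $V$. If $X$ is a variety, the class of their Koszul complex along $V$ can be taken to be torsion in $K_0(X)$.
\end{proposition}

We prove the proposition by induction on $\dim V$. The induction resembles \cite{DP} in that an ideal is studied through the fibers and divisors of a blow-up, and local data are made compatible by taking powers. In the inductive step (Lemma~\ref{lem:ascent}), a count of fiber dimensions frees one of the $n-1$ equations of a hypersurface section $W$ of $V$. The other $n-2$ are adjusted to define $V$ along $V\setminus W$, and the free equation removes their remaining zeros.

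At the base of the induction, a curve must be cut out by one function on a complete intersection surface. We prescribe the orders of this function along the exceptional curves of the blown-up surface. Once this divisorial part is subtracted, what remains is a line bundle of degree zero on each exceptional curve. In \cite{DP} the corresponding remainder only has to be bounded, whereas here it has to be trivial. We achieve this by multiplying the equations of the surface by many smooth factors and choosing how the resulting nodes are smoothed (Lemmas~\ref{lem:arcs}--\ref{lem:local}).

The closest earlier work is Lyubeznik's. Like him, we first find equations near $V$ and then use Boraty\'nski's construction, here in the form given by Murthy \cite{Mu}. The use of a torsion class in $K_0$ for locally complete intersection curves appears in \cite{Ze}. The linear equations for the orders along exceptional curves are those of Mumford's numerical pullback \cite{Mum}. The dependence of a limit line bundle on the smoothing of the nodes is known from limit linear series; see \cite{EM}. Our equations are not homogeneous, so we obtain no statement about projective varieties.

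In the local case the proposition gives the converse of the result of Do and Pham.

\begin{corollary}\label{cor:local}
Let $R$ be $k[[x_1,\ldots,x_n]]$ or $\bC\{x_1,\ldots,x_n\}$, $n\geq2$, with maximal ideal $\mm$, and let $I$ be a nonzero proper radical ideal. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\dim R/I>0$.
\item[(ii)] $I$ is the radical of an ideal generated by $n-1$ elements.
\item[(iii)] $I$ is the radical of an ideal $J$ with $\ell(J)<n$.
\item[(iv)] $I$ is the radical of an ideal $J$ with $\mm\notin\Ass(R/\overline{J^j})$ for all $j\geq1$.
\end{enumerate}
For convergent power series, they are also equivalent to:
\begin{enumerate}
\item[(v)] The germ defined by $I$ is the pole set of a function $u=c\log|J|+O(1)$, $c>0$, that is plurisubharmonic and maximal near the origin.
\end{enumerate}
\end{corollary}

\section{Preliminaries and auxiliary results}
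In this section $n\geq3$ and $r=n-2$. We write $X=\Spec A$ for a scheme as in Proposition~\ref{prop:near}, and speak of the \emph{affine case} when $X$ is a variety and of the \emph{local case} otherwise. The zero set of a tuple $F$ is $Z(F)$. A curve is a closed subscheme of pure dimension one, and lci stands for locally complete intersection.

For a proper ideal $J$ of a Noetherian local ring $(R,\mm)$, the analytic spread is $\ell(J)=\dim\bigoplus_jJ^j/\mm J^j$. It is at most $\dim R$ and at most the number of generators of $J$. The closed fiber of the blow-up of $J$ has dimension $\ell(J)-1$; compare \cite[Lemma~2.8]{DP}.

\begin{definition}
A tuple $F$ in $A$ presents a closed set $V$ if $Z(F)\cap U=V$ for some open set $U\supset V$.
\end{definition}
We can take $U=\Spec A_s$ with $s=1$ on $V$. In the local case, $F$ presents a nonempty set $V$ exactly when $Z(F)=V$. In the affine case, the Koszul homology modules of $F$ on $U$ are supported on $V$, so they are finite $A$-modules. Put
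\[
 \kappa_V(F)=\sum_i(-1)^i[H_i(F;A_s)]\in K_0(X).
\]
This class is unchanged if $F$ is multiplied by a matrix invertible near $V$. If $F=(F',g)$, the mapping cone sequence gives
\begin{equation}\label{eq:cone}
 \kappa_V(F)=\sum_i(-1)^i\chi(g;H_i(F';A_s)),\qquad
 \chi(g;M)=[M/gM]-[0:_Mg].
\end{equation}
The expression $\chi(g;M)$ is additive in $M$, and $\chi(g^j;M)=j\chi(g;M)$. Hence raising one entry of $F$ to the power $j$ multiplies $\kappa_V(F)$ by $j$.

We use two results on projective modules. The first is \cite[Theorem~2.2]{Mu}. Let $\fa$ be an lci ideal of height $c$ in a Noetherian ring $B$, and suppose that $b_1,\ldots,b_c$ induce a basis of $\fa/\fa^2$. Then there is a projective module $P$ of rank $c$ with
\begin{equation}\label{eq:murthy}
 P\twoheadrightarrow(b_1,\ldots,b_{c-1})+\fa^{(c-1)!},\qquad [P]-[B^c]=-[B/\fa]\quad\text{in }K_0(B).
\end{equation}
The second is the main theorem of Fasel--Rao--Swan \cite{FRS}: on a smooth affine variety of dimension $n\geq3$ over $k$, every stably free module of rank $n-1$ is free.

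\begin{lemma}\label{lem:global}
In the affine case, suppose that a tuple $F$ of length $n-1$ presents $V$ and that $\kappa_V(F)$ is torsion. Then $V$ is the zero set of $n-1$ functions.
\end{lemma}
\begin{proof}
Put $c=n-1$. Replacing $F_1$ by a power, we may assume that $\kappa_V(F)=0$. Since $V$ is open and closed in $Z(F)$, there is $e\in A$ that is idempotent modulo $(F)$ and satisfies $Z(F,e)=V$. Write $e(1-e)=\sum F_iy_i$. These elements define a homomorphism to $A$ from
\[
 B=k[X_1,\ldots,X_c,Y_1,\ldots,Y_c,T]\big/\big(\textstyle\sum X_iY_i-T(1-T)\big).
\]
On the open set $T\neq1$, the ideal $\fa=(X_1,\ldots,X_c,T)$ is generated by the regular sequence $X_1,\ldots,X_c$. Apply \eqref{eq:murthy} and tensor with $A$. We obtain a projective $A$-module of rank $c$ that maps onto an ideal with zero set $V$. Its class is
\[
 [A^c]-\sum_i(-1)^i[\Tor_i^B(B/\fa,A)]=[A^c]-\kappa_V(F)=[A^c].
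\]
It is stably free, and therefore free.
\end{proof}

The next lemma is the inductive step. It passes from a hypersurface section of $V$ to $V$ without increasing the number of equations.

\begin{lemma}\label{lem:ascent}
Let $V\subset X$ be closed of codimension at least two, with radical ideal $I$. Let $t\in A$ be such that $W=V\cap Z(t)$ is nonempty, and suppose that $f_1,\ldots,f_r\in I$ generate $I$ at every point of $V\setminus W$. If a tuple $w$ of length $n-1$ presents $W$, then some tuple of length $n-1$ presents $V$. In the affine case, its class can be taken to be a positive multiple of $\kappa_W(w)$.
\end{lemma}
\begin{proof}
Let $\widetilde V\subset V\times\bP^{n-2}$ be the closure of the graph of $[w]$ over $V\setminus Z(w)$. Consider the part of $\widetilde V$ over $W$ in the affine case, and the part over the closed point in the local case. It has dimension less than $\dim V\leq n-2$, so its image misses a point of $\bP^{n-2}(k)$. After a constant linear change of $w$, this point is $y=[0:\cdots:0:1]$. Put $u=(w_1,\ldots,w_r)$ and $g=w_{n-1}$. The closed set $\widetilde V\cap(V\times\{y\})$ does not meet $W\times\{y\}$, and its projection contains $V\cap Z(u)\setminus Z(w)$. We can therefore choose $s$, equal to $1$ on $W$, such that
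\[
 Z(u,g)=V\cap Z(u)=W\qquad\text{in }\Spec A_s.
\]

Choose $m\geq1$ with $t^m,g^m\in(I,u)A_s$. The map $A\to A_s/(u,g^{m+1})$ is onto, since the target is supported on $W$. Hence some $\iota\in I$ has the same image as $g^m-t^m$. Put $\tau=t^m+\iota$. Then
\[
 V\cap Z(\tau)=W,\qquad \tau\equiv g^m(1+bg)\pmod{(u)A_s}
\]
for some $b\in A_s$. Since $1+bg$ is a unit near $W$, the tuple $(u,\tau)$ presents $W$, with class $m\kappa_W(w)$.

Each $u_i$ vanishes on $W$, which is the zero set of $I^2+(\tau)$. Thus there are $j\geq1$ and $a_i\in I^2$ with $a_i\equiv u_i^j\pmod\tau$. Set
\[
 F_i=a_i+\tau f_i,\qquad 1\leq i\leq r.
\]
Since $F_i\equiv u_i^j\pmod\tau$, the tuple $(F,\tau)$ presents $W$, with class $j^rm\kappa_W(w)$. Write $Z(F,\tau)=W\sqcup W'$ with $W'$ closed. The set $W'$ does not meet $V$, because $V\cap Z(\tau)=W$.

At a point of $V\setminus W$, the function $\tau$ is a unit, so $F$ generates $I/I^2$. By Nakayama's lemma it generates $I$ there. Consequently
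\[
 A_\tau/(F)=A_\tau/IA_\tau\times A'
\]
for some ring $A'$. Lift the idempotent $(0,1)$ to $IA_\tau$ and clear denominators. This gives $G\in\tau I$ and $N\geq1$ such that $G=\tau^N$ on $\Spec A'$. It follows that
\[
 Z(F,G)=V\cup Z(F,\tau)=V\sqcup W',
\]
so $(F,G)$ presents $V$.

It remains to compute the class in the affine case. On an affine neighborhood of $V$ disjoint from $W'$, filter the modules $H_i(F)$ with quotients $\cO_M$, where $M\subset Z(F)$ is integral. If $M\subset V$, then $G=0$ on $M$, so $\chi(G;\cO_M)=0$. Also $\chi(\tau;\cO_M)=0$ in $K_0(X)$, because $M$ is closed in $X$ and $\tau$ is an endomorphism of the finite $A$-module $\cO_M$. If $M\not\subset V$, its generic point lies in $\Spec A'$, so $G=\tau^N$ on $M$. In both cases $\chi(G;\cO_M)=N\chi(\tau;\cO_M)$. By \eqref{eq:cone}, $\kappa_V(F,G)=N\kappa_W(F,\tau)$.
\end{proof}

The hypothesis on $f_1,\ldots,f_r$ requires the components of $V$ not contained in $W$ to have dimension at least two. The induction therefore stops at curves, and the remaining lemmas supply its base.

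Let $R=k[[x_1,\ldots,x_n]]$, let $Y$ be the blow-up of its maximal ideal $\mm$, and let $E=\bP^{n-1}$ be the exceptional divisor. Put $\cO(1)=\cO_Y(-E)$. We identify the sections of $\cO(j)$, $j\geq0$, with the elements of $\mm^j$. Every nonempty closed subset of $Y$ meets $E$. For a subscheme $S$, write $S_{[j]}=S\cap jE$.

An \emph{arc} is a regular curve in $Y$ meeting $E$ transversally in one point. It maps isomorphically onto a smooth curve germ in $\Spec R$. Its ring is $k[[t]]$ for any linear form $t$ that is nonzero at that point of $E$.

\begin{lemma}\label{lem:arcs}
Let $S\subset Y$ be the zero scheme of $r$ sections of positive powers of $\cO(1)$, and suppose that $\Gamma=S\cap E$ is an integral curve of arithmetic genus $g$. Let $c_1,\ldots,c_\nu$ be nonzero integers, where $\nu>3g$, and let $\cM$ be a line bundle on $S$ of degree $\sum c_i$ on $\Gamma$. For every $q\geq1$, there are arcs $B_1,\ldots,B_\nu\subset S$ such that $\cM(-\sum c_iB_i)$ is trivial on $S_{[q]}$. They can be chosen through distinct smooth points of $\Gamma$ outside any given finite set.
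\end{lemma}
\begin{proof}
We first find the points $p_i$, with $\cM|_\Gamma\cong\cO_\Gamma(\sum c_ip_i)$. This is clear if $g=0$. Otherwise fix $\nu-3g$ of them, add these to the finite set to be avoided, and divide the other indices into three blocks of size $g$. For each block, consider the map $(p_i)\mapsto\sum c_ip_i$ from $\Gamma_{\mathrm{reg}}^g$ to $\Pic\Gamma$. Its differential is dual to the map $\omega\mapsto(c_i\omega(p_i))$ on $H^0(\omega_\Gamma)$, so it is \'etale at a general tuple.

Let $U_1,U_2,U_3$ be the dense open sets on which these maps are \'etale and the points are distinct and allowed. Their images are dense and open in components of $\Pic\Gamma$. Two dense open subsets of a connected algebraic group have the whole group as their sum. Hence the set of solutions in $U_1\times U_2\times U_3$ is nonempty. It is \'etale over the product of any two factors, so a general solution consists of distinct points.

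The surface $S$ is regular at each $p_i$. Choose any arcs $B_i\subset S$ through these points, and suppose that $\cM(-\sum c_iB_i)$ is trivial on $S_{[j]}$ for some $j\geq1$. By the exact sequence
\[
 0\to\cO_\Gamma(j)\to\cO^*_{S_{[j+1]}}\to\cO^*_{S_{[j]}}\to1,
\]
its restriction to $S_{[j+1]}$ comes from a class in $H^1(\Gamma,\cO(j))$. Choose formal coordinates $t,y$ on $S$ at $p_i$, with $E=\{t=0\}$ and $B_i=\{y=0\}$. Replacing $B_i$ by $\{y=\gamma t^j\}$, $\gamma\in k$, changes this class by that of the principal part $c_i\gamma t^j/y$, up to sign. These principal parts span $H^1(\Gamma,\cO(j))$, because $\nu>2g-2$ gives $H^1(\Gamma,\cO(j)(\sum p_i))=0$. We can thus make the class zero, and the lemma follows by induction on $j$.
\end{proof}

We next describe the dual graph of the exceptional curve that we shall construct. Fix integers $d\geq2$, $\nu\geq1$ and $\sigma\geq1$. A \emph{word} is a sequence $\alpha$ of length $|\alpha|\leq r$ with entries in $\{1,\ldots,\nu\}$. A \emph{vertex} is a tuple $v=(v_1,\ldots,v_r)$ in which $v_i$ is either $0$ or a word of length $i$. Let $|v|$ be the number of nonzero entries, and put $d_v=d^{r-|v|}$. Let $\delta_v=1$ for $v=0$, and $\delta_v=0$ otherwise.

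Two vertices $v,v'$ are adjacent if they differ in exactly one place $i$. They are then joined by $d_v$ edges if $v_i'\neq0$, and by $d\,d_v$ edges if $v_i'=0$. This rule is symmetric in $v$ and $v'$, and we say that these edges have type $i$.

For a word $\alpha$, let $v(\alpha)$ be the vertex whose entries are the nonempty initial segments of $\alpha$, followed by zeros. If $\beta$ is obtained by appending one letter to $\alpha$, we call it a child of $\alpha$. We then declare one edge $e_\beta$ between $v(\alpha)$ and $v(\beta)$ to be \emph{special}. All other edges are \emph{ordinary}. Each special edge has an ordinary edge parallel to it, since $d\geq2$.

\begin{lemma}\label{lem:weights}
For arbitrarily large integers $q$, there are integers $m\geq1$, $a_v$ and $n_e$, with $q\leq n_e<2q$, having the following properties.
\begin{enumerate}
\item[(a)] Parallel ordinary edges have the same $n_e$. For a special edge parallel to them, $n_e$ is larger by one.
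\item[(b)] If $e$ joins $v$ to $v'$, then $\phi_{e,v}=(a_v-a_{v'})/n_e$ is a nonzero integer.
\item[(c)] For every vertex $v$, one has $d_va_v+\sum_{e\ni v}\phi_{e,v}=m\sigma\delta_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose distinct rational numbers $\lambda_\alpha\in(1,2)$ for the nonempty words, and take $q$ large and divisible. For an ordinary edge along which an entry changes from $0$ to $\alpha$, put $n_e=\lambda_\alpha q$. For the other ordinary edges put $n_e=q$, and use (a) for the special ones.

With $m=1$, condition (c) is a linear system for the $a_v$. Its matrix is $\operatorname{diag}(d_v)+q^{-1}L_q$, where the graph Laplacian $L_q$ converges as $q\to\infty$. For large $q$ it has a unique rational solution, given by a Neumann series. Since $|v|$ is the distance from $0$ to $v$, the limit $b_v=\lim q^{|v|}a_v$ exists. One has $b_0=\sigma/d^r$ and, for $v\neq0$,
\[
 b_v=\sum_{v_i\neq0}\frac{d}{\lambda_{v_i}}\,b_{v^{(i)}},
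\]
where $v^{(i)}$ is obtained by replacing $v_i$ by $0$. Hence
\[
 b_v=b_0\,|v|!\prod_{v_i\neq0}\frac{d}{\lambda_{v_i}}>0.
\]
If $v,v'$ are adjacent, then either $|v|\neq|v'|$, or $|v|=|v'|$ and $b_v\neq b_{v'}$. In both cases $a_v\neq a_{v'}$ for large $q$. Multiplying the solution by a sufficiently divisible $m$ gives (b).
\end{proof}

Now let $D\subset Y$ be a nonempty lci curve with no component in $E$, and let $\sigma$ be the length of $\Sigma=D\cap E$. Take $d\geq2$ so large that $\cI_D(d)$ and $\cI_\Sigma(d-1)$ are globally generated and $H^0(Y,\cI_D(d))\to H^0(E,\cI_\Sigma(d))$ is onto. Choose general sections $f_1,\ldots,f_r$ of $\cI_D(d)$. At each point of $\Sigma$ they form part of a minimal system of generators of $\cI_D$, which has $r+1$ elements. By Bertini's theorem they define a divisor with simple normal crossings on $E\setminus\Sigma$. Their common zero scheme in $E$ is an irreducible, generically reduced complete intersection curve, so it is integral.

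Choose $\nu$ greater than three times the arithmetic genus of every complete intersection curve in $E$ whose equations have degrees $1$ or $d$. Put $d_i=d+\nu^i$ for $1\leq i\leq r$. Then choose the data of Lemma~\ref{lem:weights} with
\begin{equation}\label{eq:q}
 q\geq\sigma+\#\{\text{edges}\},\qquad q\geq d_1+\cdots+d_r.
\end{equation}
All these numbers are fixed before the following geometric choices are made.

Consider a family of sections $l_\alpha$ of $\cO(1)$, indexed by the nonempty words. We call it \emph{transverse} if the hyperplanes it defines in $E$ avoid $\Sigma$ and, together with the $f_i$, form a divisor with simple normal crossings on $E\setminus\Sigma$. For a vertex $v$, let $S_v\subset Y$ be defined by $r$ equations, the $i$th being $f_i$ if $v_i=0$ and $l_{v_i}$ otherwise. Put $\Gamma_v=S_v\cap E$.

For a transverse family, $\Gamma_v$ is an integral curve of degree $d_v$, and it is smooth if $v\neq0$. Two of these curves meet only if their vertices are adjacent. By B\'ezout's theorem, their intersection points can be identified with the edges joining the two vertices. We call these points \emph{nodes}. Exactly $r+1$ of the sections $f_i,l_\alpha$ vanish at a node $e$, and near $e$ they cut out an arc $B_e$. The curve $D$ is a Cartier divisor on $S_0$ and is disjoint from the other $S_v$. Set
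\begin{equation}\label{eq:Lv}
 \cL_v=\cO_{S_v}\Big(\delta_vmD-\sum_{e\ni v}\phi_{e,v}B_e\Big)\otimes\cO(-a_v).
\end{equation}
By Lemma~\ref{lem:weights}(c), this bundle has degree zero on $\Gamma_v$.

\begin{lemma}\label{lem:configuration}
The transverse family and the identification of nodes with edges can be chosen so that $\cL_v$ is trivial on $(S_v)_{[q]}$ for every $v$.
\end{lemma}
\begin{proof}
For any transverse family, the arcs between $S_v$ and a neighbor $S_{v'}$ add up to the divisor on $S_v$ of one section of $\cO(1)$ or $\cO(d)$. The coefficient $\phi_{e,v}$ is the same for all ordinary edges between $v$ and $v'$. Therefore
\begin{equation}\label{eq:special}
 \cL_v\cong\cO_{S_v}\Big(\delta_vmD-\sum_{e\ni v,\ e\text{ special}}c_{e,v}B_e\Big)\otimes\cO(h_v),
\end{equation}
where $c_{e,v}$ is the difference between $\phi_{e,v}$ and its value on a parallel ordinary edge. The integers $c_{e,v}$ and $h_v$ depend only on the numerical data, and $c_{e,v}\neq0$ by Lemma~\ref{lem:weights}(a) and (b).

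If $v$ is not of the form $v(\alpha)$, it lies on no special edge. Degree zero then forces $h_v=0$, so $\cL_v$ is trivial. If $v=v(\alpha)$ with $|\alpha|=r$, then $\Gamma_v$ is a line. In this case $\cL_v$ is trivial on $\Gamma_v$, and hence on $(S_v)_{[q]}$, because $H^1(\bP^1,\cO(j))=0$ for $j\geq1$.

We treat the words with $|\alpha|<r$ one at a time, in order of increasing length, and construct the family as we go. When $\alpha$ is reached, the surface $S_{v(\alpha)}$ is known, as is the arc $B_{e_\alpha}$ if $\alpha$ is nonempty. The unknown terms in \eqref{eq:special} are the $\nu$ arcs $B_{e_\beta}$ for the children $\beta$ of $\alpha$. By Lemma~\ref{lem:arcs}, we can choose them so that the right-hand side is trivial on $(S_{v(\alpha)})_{[q]}$. We require their points $p_\beta\in\Gamma_{v(\alpha)}$ to lie outside $\Sigma$ and outside all hypersurfaces already chosen, apart from the $r$ that define $\Gamma_{v(\alpha)}$.

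For each child $\beta$ in turn, take a general hyperplane of $E$ through $p_\beta$. It avoids $\Sigma$ and the points of the other children, and it is transverse to $\Gamma_{v(\alpha)}$ at $p_\beta$. By Bertini's theorem it is transverse, away from $p_\beta$, to all strata of the divisor chosen so far. Since the arc through $p_\beta$ is a smooth curve germ in $\Spec R$, the equation of this hyperplane lifts to an element $l_\beta\in\mm$ vanishing on the arc. Identify the node $p_\beta$ with $e_\beta$. Later choices do not affect the right-hand side of \eqref{eq:special} for $v(\alpha)$.
\end{proof}

The bundles $\cL_v$ are now trivial separately. To glue their trivializations, we smooth the union of the surfaces $S_v$. Each node contributes one free parameter, and the condition $\phi_{e,v}\neq0$ ensures that this parameter controls the gluing at that node.

\begin{lemma}\label{lem:local}
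Let $(R,\mm)$ be a regular local $k$-algebra of dimension $n$ with residue field $k$. Let $D$ be a nonempty lci curve in the blow-up of $\mm$, with no component in the exceptional divisor, and let $\fd\subset R$ be the ideal of its scheme-theoretic image. There are $F_1,\ldots,F_r\in\fd$ and integers $m,N\geq1$ with the following property. Whenever $F_i'\in F_i+(\mm^N\cap\fd)$, the saturation of $(F_1',\ldots,F_r')+\fd^m$ with respect to $\mm$ is generated by $n-1$ elements.
\end{lemma}
\begin{proof}
The hypotheses, the ideal $\fd$, saturation and the minimal number of generators are compatible with completion. Since $\fd$ is dense in $\fd\widehat R$, we may assume that $R=k[[x_1,\ldots,x_n]]$. Note that $\mm^j\cap\fd=H^0(Y,\cI_D(j))$.

Take the family of Lemma~\ref{lem:configuration}, and put
\[
 P_i=f_i\prod_{|\alpha|=i}l_\alpha\in\mm^{d_i},\qquad \Gamma=\bigcup_v\Gamma_v.
\]
Then $\Gamma$ is the complete intersection of the $P_i$ in $E$. Fix a linear form $t$ that vanishes at no node.

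Let $\Xi$ be the disjoint union of $D$ and all the arcs $B_e$. By \eqref{eq:q}, $\Xi\cap E$ has length at most $q$, so it imposes independent conditions on forms of every degree $j\geq q$. Successive approximation shows that $\mm^j\to H^0(\Xi,\cO(j))$ is onto for $j\geq q$. For each node $e$ of type $i$, we can therefore choose a section $\Theta_e$ of $\cO(d_i+q)$ that vanishes on $D$ and on all other arcs, but not at $e$.

Given units $u_e\in k[[t]]$ and elements $\rho_i\in\mm^{d_i+3q}\cap\fd$, set
\begin{equation}\label{eq:F}
 F_i'=P_i-\sum_{e\text{ of type }i}t^{n_e-q}u_e\Theta_e+\rho_i.
\end{equation}
Let $S\subset Y$ be the zero scheme of the $F_i'$, regarded as sections of $\cO(d_i)$. Since $S\cap E=\Gamma$, it is an lci surface on which $E$ is a Cartier divisor. The scheme $T=S_{[q]}$ does not depend on $u$ or $\rho$. It is obtained by gluing the schemes $T_v=(S_v)_{[q]}$ along the $(B_e)_{[q]}$. At a point of $\Sigma$, each $F_i'$ is a unit multiple of $f_i$ modulo $\cI_D(-E)$. Thus $D$ is a Cartier divisor on $S$, with the same local equations as on $S_0$.

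We first describe $S$ near a node $e$ of type $i$, joining $v$ to $v'$. Label the vertices so that $\phi=\phi_{e,v}>0$, and trivialize $\cO(1)$ by $t$. Let $\xi,\eta$ be the two factors of $P_i$ that vanish at $e$, with $\xi=0$ on $S_v$ and $\eta=0$ on $S_{v'}$. For $h\neq i$, let $y_h$ be the factor of $P_h$ that vanishes at $e$. Together with $t$, these functions form a regular system of parameters of $\cO_{Y,e}$.

Put $\psi_{e'}=t^{n_{e'}}u_{e'}$ for every node $e'$. After division by units, and up to terms divisible by $t^{3q}$, the equations of $S$ are
\[
 y_h=\sum_{e'}\psi_{e'}\theta_{h,e'}\quad(h\neq i),\qquad
 \xi\eta=\sum_{e'}\psi_{e'}\theta_{i,e'}.
\]
The coefficients $\theta$ do not depend on $u$ or $\rho$. On $B_e$, the function $\theta_{i,e}$ restricts to a unit $\vartheta_e\in k[[t]]$, and $\theta_{i,e'}$ vanishes for $e'\neq e$. Hence
\[
 \sum_{e'}\psi_{e'}\theta_{i,e'}=\vartheta_e\psi_e+\xi L'+\eta L''+\sum_{h\neq i}y_hL_h,
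\]
where $L',L'',L_h$ are linear forms in the $\psi_{e'}$ with fixed coefficients in $\cO_{Y,e}$. Put $\tilde\xi=\xi-L''$ and $\tilde\eta=\eta-L'$, and substitute the equations for the $y_h$. On $S$ we obtain
\begin{equation}\label{eq:node}
 \tilde\xi\tilde\eta=t^{n_e}\varepsilon_e,\qquad
 \varepsilon_e\equiv\vartheta_eu_e+t^{-n_e}Q_e(\psi)\pmod{t^q},
\end{equation}
where $Q_e$ is a quadratic form with fixed coefficients in $\cO_{Y,e}$. Here we used $3q-n_e>q$. Every $\psi_{e'}$ is divisible by $t^q$, and $n_e<2q$. So $\varepsilon_e$ is a unit, and $\tilde\xi\equiv\xi$, $\tilde\eta\equiv\eta$ modulo $t^q$.

Define a Cartier divisor $\Delta$ on $S$ as follows. Near a point of $\Gamma_v$ that is not a node, it is $mD+a_vE$. At the node $e$, it has the equation
\begin{equation}\label{eq:Delta}
 t^{a_{v'}}\tilde\xi^{\,\phi}=t^{a_v}\varepsilon_e^{\phi}\,\tilde\eta^{-\phi}.
\end{equation}
These descriptions agree on overlaps by \eqref{eq:node}, and $\Delta=mD$ on $S\setminus E$.

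By \eqref{eq:Delta}, the divisor $\Delta-a_vE$ restricts on $T_v$ to $\delta_vmD-\sum\phi_{e,v}B_e$. Thus $\cO_S(-\Delta)|_T$ is obtained by gluing the bundles $\cL_v^{-1}|_{T_v}$. Over $(B_e)_{[q]}$, the generator $t^{a_{v'}}\xi^\phi$ of $\cL_{v'}^{-1}$ is identified with $\varepsilon_e^\phi$ times the generator $t^{a_v}\eta^{-\phi}$ of $\cL_v^{-1}$. Fix trivializations of all the bundles $\cL_v|_{T_v}$. They glue precisely when
\[
 (\varepsilon_e|_{B_e})^\phi=\gamma_e\quad\text{in }k[t]/(t^q)
\]
for every $e$, where the units $\gamma_e$ do not depend on $u$ or $\rho$.

Lift $\gamma_e$ to $k[[t]]$ and choose a $\phi$th root $\gamma_e'$. By \eqref{eq:node}, it suffices to solve
\[
 u_e=\vartheta_e^{-1}\big(\gamma_e'-t^{-n_e}Q_e(\psi)|_{B_e}\big)\qquad\text{for all }e.
\]
The right-hand sides are units. If two families $u$ agree modulo $t^j$, the corresponding right-hand sides agree modulo $t^{j+1}$. Iteration therefore gives a solution, and we fix it. For this $u$ and every $\rho$, the bundle $\cL=\cO_S(\Delta)$ is trivial on $T$.

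By \eqref{eq:q} and adjunction, $H^1(\Gamma,\cO(j))=0$ for $j\geq q$. The exact sequences
\[
 0\to\cL(j+1)\to\cL(j)\to\cO_\Gamma(j)\to0,
\]
together with Serre vanishing for large $j$, give $H^1(S,\cL(q))=0$. A trivializing section on $T$ thus lifts to $S$, and the lift vanishes nowhere. Hence $\Delta$ is principal, and $mD$ is the divisor of a regular function on $S\setminus E$.

The scheme $S\setminus E$ is the punctured spectrum of $R/(F')$, which is a complete intersection of dimension two. The function therefore extends, and we lift it to $G\in R$. The ideal $(F',G)$ is a complete intersection of dimension one, so it is saturated. It agrees with $(F')+\fd^m$ on the punctured spectrum. To finish, let $F_i$ be given by \eqref{eq:F} with $\rho_i=0$, and take $N=3q+\max d_i$.
\end{proof}

\begin{lemma}\label{lem:lci}
Every nonzero effective one-cycle $z$ on $X$ has the same support as an lci curve $D$. In the affine case, $D$ can be chosen so that its cycle is a positive multiple of $z$.
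\end{lemma}
\begin{proof}
The support of $z$ becomes regular after finitely many blow-ups of closed points. We argue by induction on their number, allowing the ambient space to be any of the intermediate blow-ups.

In the local case, a regular curve is lci, which starts the induction. Each strict transform of the support is finite over the henselian ring $A$, so it is the disjoint union of its localizations at closed points. To descend through the blow-up of a point $p$, apply Lemma~\ref{lem:local} to the part of the lci curve lying over $p$ and keep the other parts.

In the affine case the ambient varieties are quasi-projective, and we use a general position remark. Let $D$ be a curve that is lci except possibly at a point $p$. Take sections $F_1',\ldots,F_r'$ of $\cI_D$ twisted by a sufficiently ample line bundle, trivialized at $p$. We may prescribe them modulo $\mm_p^N\cI_D$ and choose them generally otherwise. Matrices of size $r\times(r+1)$ drop rank in codimension two. Hence the $F_i'$ form part of a minimal system of generators of $\cI_D$ at every closed point of $D\setminus\{p\}$. There the ideal $(F')+\cI_D^m$ has the form $(F',g^m)$. So, away from $p$, it defines an lci curve with cycle $m[D]$.

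If the support of $z$ is smooth, apply this remark to each component, with no condition at $p$ and with $m$ equal to its coefficient in $z$. For the inductive step, suppose that the blow-up of a point $p$ of the support contains an lci curve whose cycle is a positive multiple of the strict transform of $z$. Let $D$ be its image. Choose $F,m,N$ by Lemma~\ref{lem:local} for the local ring at $p$, and choose $F'$ as in the remark with $F'\equiv F$ modulo $\mm_p^N\cI_D$. The saturation of $(F')+\cI_D^m$ at $p$ defines an lci curve with cycle $m[D]$.
\end{proof}

\section{Proof of the main theorems}

We begin with Proposition~\ref{prop:near}. Condition $(*)$ is needed only to control the class in $K_0(X)$, and can be ignored in the local case.

\begin{proof}[Proof of Proposition~\ref{prop:near}]
We use induction on $\dim V$. Suppose first that $\dim V=1$. In the local case, Lemma~\ref{lem:lci} gives $n-1$ equations directly.

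In the affine case, the cycle $z$ in $(*)$ is effective with support $V$. Let $D$ be the curve given by Lemma~\ref{lem:lci}, with conormal module $\cN$. We apply Ferrand's doubling \cite{Fe,Sz}. Since $\cN$ has rank at least two on an affine curve, it has $(\det\cN)^{-1}$ as a quotient. The kernel of $\cI_D\to(\det\cN)^{-1}$ defines an lci curve $D_2$ with cycle $2[D]$. Its conormal module has trivial determinant and is therefore free.

Lifts $w_1,\ldots,w_{n-1}$ of a basis present $V$, and $\kappa_V(w)=[\cO_{D_2}]$. The Riemann--Roch theorem for a regular embedding with trivial normal bundle gives
\[
 \ch[\cO_{D_2}]=[D_2]=0\quad\text{in }\CH_*(X)\otimes\bQ,
\]
and $\ch$ is injective on $K_0(X)\otimes\bQ$; see \cite[Chapter~18]{Fu}. Thus $\kappa_V(w)$ is torsion.

Now let $\dim V=c\geq2$, let $I$ be the ideal of $V$, and let $V_1,\ldots,V_b$ be its components of dimension $c$. At their generic points, $I$ is generated by $n-c\leq r$ elements. Choose $f_1,\ldots,f_r\in I$ that generate it at all these points. By prime avoidance, there is $t\in A$ that vanishes identically on no $V_j$, but vanishes on each of the following closed sets:
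\begin{itemize}
\item the set of points of $V$ at which $f_1,\ldots,f_r$ do not generate $I$;
\item the components of $V$ of dimension less than $c$;
\item the support of $z$, and one closed point of each $V_j$.
\end{itemize}
Put $W=V\cap Z(t)$. It is nonempty of dimension $c-1$. Each of its components is either a smaller component of $V$ or a component of some $V_j\cap Z(t)$, and the latter have dimension $c-1$. In particular $W$ has no component of dimension zero.

We check $(*)$ for $W$ in the affine case. If $c\geq3$, every one-dimensional component of $W$ is a component of $V$, so the same cycle $z$ works. If $c=2$, use
\[
 z+N\sum_{j=1}^b\dv(t|_{V_j})
\]
with $N$ large. This cycle has class zero and has positive coefficient along every component of $W$.

By induction, $W$ is presented by a tuple of length $n-1$, with torsion class in the affine case. Lemma~\ref{lem:ascent} gives the same conclusion for $V$.
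\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Assume (i). Since $R$ is factorial, the zero set of $I$ is $Z(h)\cup V'$, where $h\in R$ and $V'$ is the union of the components of codimension at least two. If $V'$ is empty, the single equation $h$ suffices. Otherwise $n\geq3$, and Proposition~\ref{prop:near} gives $V'=Z(F_1,\ldots,F_{n-1})$. The functions $hF_i$ then prove (ii).

Condition (ii) implies (iii), since the analytic spread is at most the number of generators. By McAdam's theorem \cite{McA}, $\ell(J)=n$ if and only if $\mm\in\Ass(R/\overline{J^j})$ for some $j$. Hence (iii) and (iv) are equivalent. Condition (iv) excludes $I=\mm$, so it implies (i).

For convergent series, (v) implies (iii) by \cite[Lemma~2.6]{DP}. Conversely, let $F$ be a tuple as in (ii), defined on a ball $\Omega$. We recall the classical argument that $u=\log|F|$ is maximal. Let $v$ be plurisubharmonic with $\{v>u\}\Subset\Omega$. Every irreducible component of a fiber of $F$ has positive dimension and is therefore noncompact. On such a component $u$ is constant, and $v\leq u$ outside a compact set. The maximum principle gives $v\leq u$ on the component, hence on $\Omega$.
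\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
We may assume that $V$ is nonempty. If it has no isolated point and satisfies $(*)$, apply Proposition~\ref{prop:near} and Lemma~\ref{lem:global}. When all components have dimension at least two, $(*)$ holds with $z=0$.

Conversely, suppose that $V=Z(F)$ with $F$ of length $n-1$. By Krull's theorem, $V$ has no isolated point. Regard $F$ as a section of the trivial bundle of rank $n-1$, and let $z$ be a cycle on $V$ representing its localized top Chern class. By \cite[Proposition~14.1]{Fu}, $z$ has positive coefficient along each one-dimensional component of $V$, and its class on $X$ is the top Chern class of the trivial bundle. This proves $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Krull's theorem. Let $V\subset\bA^n$ have no isolated point, and write $V=Z(h)\cup V'$, where $V'$ is the union of the components of codimension at least two. If $V'$ is empty, one equation suffices. Otherwise $n\geq3$, and $V'$ satisfies $(*)$ because $\CH_1(\bA^n)=0$. Theorem~\ref{thm:smooth} gives $V'=Z(F_1,\ldots,F_{n-1})$, and then $V=Z(hF_1,\ldots,hF_{n-1})$.
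\end{proof}

\begin{thebibliography}{McA80}
\bibitem[Bo78]{Bo} M.~Boraty\'nski, A note on set-theoretic complete intersection ideals, \emph{J. Algebra} \textbf{54}, no.~1, 1--5 (1978).
\bibitem[Br79]{Br} H.~Bresinsky, Monomial space curves in $\bA^3$ as set-theoretic complete intersections, \emph{Proc. Amer. Math. Soc.} \textbf{75}, 23--24 (1979).
\bibitem[CN78]{CN} R.~C.~Cowsik and M.~V.~Nori, Affine curves in characteristic $p$ are set theoretic complete intersections, \emph{Invent. Math.} \textbf{45}, no.~2, 111--114 (1978).
\bibitem[DP26]{DP} T.~D.~Do and H.~H.~Pham, Local-to-global maximality for plurisubharmonic functions with locally analytic singularities, arXiv preprint (October 2026).
\bibitem[EE73]{EE} D.~Eisenbud and E.~G.~Evans, Every algebraic set in $n$-space is the intersection of $n$ hypersurfaces, \emph{Invent. Math.} \textbf{19}, 107--112 (1973).
\bibitem[EM02]{EM} E.~Esteves and N.~Medeiros, Limit canonical systems on curves with two components, \emph{Invent. Math.} \textbf{149}, 267--338 (2002).
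\bibitem[FRS12]{FRS} J.~Fasel, R.~A.~Rao and R.~G.~Swan, On stably free modules over affine algebras, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{116}, 223--243 (2012).
\bibitem[Fe75]{Fe} D.~Ferrand, Courbes gauches et fibr\'es de rang $2$, \emph{C. R. Acad. Sci. Paris S\'er. A} \textbf{281}, A345--A347 (1975).
\bibitem[Fu98]{Fu} W.~Fulton, \emph{Intersection Theory}, second edition, Springer, Berlin (1998).
\bibitem[GS18]{GS} M.~Granger and M.~Schulze, Deforming monomial space curves into set-theoretic complete intersection singularities, arXiv:1804.01316 (2018).
\bibitem[Ha68]{Ha} R.~Hartshorne, Cohomological dimension of algebraic varieties, \emph{Ann. of Math.} (2) \textbf{88}, 403--450 (1968).
\bibitem[Ly88]{Ly88} G.~Lyubeznik, The number of equations needed to define an algebraic set, \emph{Bull. Amer. Math. Soc.} \textbf{19}, 273--276 (1988).
\bibitem[Ly92]{Ly92} G.~Lyubeznik, The number of defining equations of affine algebraic sets, \emph{Amer. J. Math.} \textbf{114}, 413--463 (1992).
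\bibitem[McA80]{McA} S.~McAdam, Asymptotic prime divisors and analytic spreads, \emph{Proc. Amer. Math. Soc.} \textbf{80}, no.~4, 555--559 (1980).
\bibitem[Mo82]{Moh} T.~T.~Moh, A result on the set-theoretic complete intersection problem, \emph{Proc. Amer. Math. Soc.} \textbf{86}, 19--20 (1982).
\bibitem[MK78]{MK} N.~Mohan Kumar, On two conjectures about polynomial rings, \emph{Invent. Math.} \textbf{46}, 225--236 (1978).
\bibitem[Mum61]{Mum} D.~Mumford, The topology of normal singularities of an algebraic surface and a criterion for simplicity, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{9}, 5--22 (1961).
\bibitem[Mur94]{Mu} M.~P.~Murthy, Zero cycles and projective modules, \emph{Ann. of Math.} (2) \textbf{140}, 405--434 (1994).
\bibitem[NR54]{NR} D.~G.~Northcott and D.~Rees, Reductions of ideals in local rings, \emph{Proc. Cambridge Philos. Soc.} \textbf{50}, 145--158 (1954).
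\bibitem[St72]{St} U.~Storch, Bemerkung zu einem Satz von M.~Kneser, \emph{Arch. Math.} \textbf{23}, 403--404 (1972).
\bibitem[Sz79]{Sz} L.~Szpiro, \emph{Lectures on Equations Defining Space Curves}, Tata Institute of Fundamental Research, Bombay (1979).
\bibitem[Ze05]{Ze} Z.~M.~Zeng, Set theoretic complete intersection for curves in a smooth affine algebra, arXiv:math/0508221 (2005).
\end{thebibliography}
\end{document}
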